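\documentclass[12pt,twoside]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\x}{{\mathbf x}}
\newcommand{\one}{{\mathbf 1}}

\evensidemargin \oddsidemargin
\parskip=\medskipamount

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\title[Twin practical numbers]{On twin practical numbers and the divisors of $x^n-1$}
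\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent Margenstern conjectured in 1991 that the number of $n\le X$ for which $n$ and $n+2$ are both practical is asymptotic to a positive constant times $X/(\log X)^2$. We prove this conjecture. We obtain an asymptotic formula of the same shape for the number of primes $q\le X$ with $q-1$ practical, and for the number of $n\le X$ such that $x^n-1$ and $x^{n+1}-1$ both have divisors of every degree in $\Z[x]$. The results hold for general shifts and are unconditional.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

In \cite{T1} and \cite{T2}, Thompson studied the integers $n$ for which $x^n-1$ has a divisor of every degree up to $n$. Such an $n$ is called \textit{$\varphi$-practical} if the divisors are taken in $\Z[x]$, and \textit{$p$-practical} if they are taken in $\F_p[x]$. The names refer to the \textit{practical} numbers, which are the $n$ such that every integer in $[1,n]$ is a sum of distinct divisors of $n$. All of these are closely tied to the \textit{$t$-dense} numbers, whose consecutive divisors have ratio at most $t$.

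We will say that a set is of \textit{practical type} if it is the set of practical numbers, the set of $\varphi$-practical numbers, or the set of $t$-dense numbers for a fixed $t\ge2$. By work of Weingartner \cite{W1} and of Pomerance, Thompson and Weingartner \cite{PTW}, each of these sets has a counting function asymptotic to a positive constant times $X/\log X$. They thus satisfy an analogue of the prime number theorem. The analogue of the Hardy--Littlewood twin prime conjecture was posed by Margenstern \cite[Conjecture 2]{Mar}.

\begin{conjecture}[Margenstern]\label{conj}
There is a constant $c>0$ such that
$$\#\{n\le X: n\ \hbox{and}\ n+2\ \hbox{are practical}\}\sim \frac{cX}{(\log X)^2}.$$
\end{conjecture}

Even the order of magnitude of this count has been unknown. The best bounds that we know of are those of Pomerance and Weingartner \cite{PW}, who showed that
$$\frac{X}{(\log X)^{9.5367}}\ll\#\{n\le X: n\ \hbox{and}\ n+2\ \hbox{are practical}\}\ll\frac{X}{(\log X)^2}.$$
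For a fixed odd $h$, they also showed that
$$\frac{X}{(\log X)^{3.1648}}\ll\#\{q\le X: q\ \hbox{is prime},\ q+h\ \hbox{is practical}\}\ll\frac{X}{(\log X)^2},$$
and they conjectured that the upper bound is sharp.

We give asymptotic formulas in both problems. If $\cA$ is of practical type or is the set of primes, put
$$C_\cA(d)=\lim_{X\to\infty}\frac{\#\{n\le X: n\in\cA,\ d\mid n\}}{X/\log X},\qquad \rho_\cA(s)=\sum_{d\mid s}d\,\mu(s/d)\,C_\cA(d).$$
The limits exist by Lemma \ref{counts}. For the primes, $\rho_\cA(s)=\mu(s)$. Let $c_s(n)=\sum_{d\mid(s,n)}d\,\mu(s/d)$ be the Ramanujan sum.

\begin{theorem}\label{main}
Let $\cA$ be of practical type, let $\cB$ be either of practical type or the set of primes, and let $h$ be a nonzero integer. As $X\to\infty$,
$$\#\{n\le X: n\in\cB,\ n+h\in\cA\}=(\fS+o(1))\frac{X}{(\log X)^2},$$
where $\fS$ is the sum of the absolutely convergent series
$$\fS=\sum_{s=1}^\infty\frac{c_s(h)\,\rho_\cA(s)\,\rho_\cB(s)}{\varphi(s)^2}.$$
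\end{theorem}

\begin{theorem}\label{positive}
We have $\fS>0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\cB$ is of practical type and $h$ is even;
\item[(ii)] $\cB$ is the set of primes and $h$ is odd;
\item[(iii)] $\cA$ is the set of $\varphi$-practical numbers, $\cB$ is of practical type and $h$ is odd.
\end{enumerate}
\end{theorem}

Practical numbers greater than $1$ are even, so for them the parity conditions in (i) and (ii) are necessary.

\begin{corollary}
Conjecture \ref{conj} is true. Moreover, each of the following counts is asymptotic to a positive constant times $X/(\log X)^2$:
\begin{enumerate}
\item[(i)] the number of primes $q\le X$ with $q+h$ practical, for any fixed odd $h$;
\item[(ii)] the number of primes $q\le X$ such that $x^{q-1}-1$ has a divisor of every degree in $\Z[x]$;
\item[(iii)] the number of $n\le X$ such that $x^n-1$ and $x^{n+h}-1$ both have divisors of every degree in $\Z[x]$, for any fixed $h\ge1$.
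\end{enumerate}
\end{corollary}

Reducing modulo $p$ shows that the counts in (ii) and (iii) remain $\gg X/(\log X)^2$ when $\Z[x]$ is replaced by $\F_p[x]$.

The proof rests on a bilinear estimate, Lemma \ref{key}, for integers that have a prime factor in each of several prescribed ranges. Almost all members of a set of practical type have such factors. Estimates of this kind were introduced in OpenAI's work on the prime factors of $q-1$ \cite{OAI}, which builds on ideas of Helfgott and Radziwi\l\l\ \cite{HR} and of Pilatte \cite{Pil}. They have been developed further in \cite{LWW}, \cite{Lic} and \cite{Two}.

We need coefficients supported on integers with many small prime factors, and we prove the required estimate in full, using no theorem from those papers. The plan of the proof does come from \cite{OAI}: one passes to a determinant equation, subtracts its major arcs, pads both sides with extra primes, and bounds a high moment of the resulting matrix. We bound the moment in a different way. One of our prescribed primes is far larger than the product of all the others, and this allows the matrix Chernoff inequality to replace the combinatorial analysis of closed paths. Our treatment of the major arcs uses ideas of Matom\"aki and Radziwi\l\l\ \cite{MR}.

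We end this section with notation. The letters $p$, $q$ and $z$, with or without decorations, denote primes. We write $P(n)$ and $P^-(n)$ for the largest and smallest prime factors of $n$, with $P(1)=1$ and $P^-(1)=\infty$. We write $n_{\le y}$ for the largest divisor of $n$ composed of primes $\le y$, and define $n_{<y}$ similarly. As usual, $\tau(n)$ and $\sigma(n)$ are the number and the sum of the divisors of $n$, and $e(\beta)=e^{2\pi i\beta}$. The symbol $\|\cdot\|$ denotes the operator norm of a matrix, the Euclidean norm of a vector, or the distance from a real number to $\Z$.

Throughout, $X$ is large and
$$L=\log X,\qquad w=\exp(L^{9/10}),\qquad W=X^{1/2}\exp(-L^{1/2}).$$
Implied constants may depend on $\cA$, $\cB$, $h$ and other fixed parameters. A quantity is \textit{negligible} if it is $O(XL^{-A})$ for every fixed $A$. A set is negligible if the number of its elements up to $4X$ is negligible.

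\section{Preliminary lemmas}

Let $\cA$ be of practical type. Put $\theta(n)=\sigma(n)+1$, $n+2$ or $tn$, according as $\cA$ consists of the practical, $\varphi$-practical or $t$-dense numbers. In each case
$$\theta(n)=t_1g(n)+t_0,\qquad n\le\theta(n)\ll n\log\log(3n),$$
where $g$ is multiplicative and $t_0,t_1$ are constants. Let $\cC$ be the set of $n$ such that $p\le\theta(n_{<p})$ for every $p\mid n$. The criteria of Stewart, Sierpi\'nski and Tenenbaum give $\cA=\cC$ in the practical and $t$-dense cases (see \cite[\S1]{PW}). Thompson \cite{T1} showed that $\cA\subset\cC$ in the $\varphi$-practical case. In all cases (see \cite[\S1]{PTW}), if $m\in\cA$ and $p>P(m)$, then
\begin{equation}\label{grow}
p\le\theta(m)\ \Longrightarrow\ mp\in\cA,\qquad p\le m+1\ \Longrightarrow\ mp^j\in\cA\quad(j\ge1).
\end{equation}

We will need three facts about $\varphi$-practical numbers from \cite[\S\S3--4]{PTW}. Let $\cG_m$ be the set of integers $mp_1\cdots p_k$, $k\ge0$, with $P(m)<p_1<\dots<p_k$ and $p_i\le mp_1\cdots p_{i-1}+2$ for each $i$. First, $\#\{n\le X:n\in\cG_m\}/(X/L)$ has a limit for each $m$. Second, the $\varphi$-practical numbers are the disjoint union of the sets $\cG_m$ as $m$ runs over certain $\varphi$-practical numbers called \textit{starters}. Third, there are $O(y\exp(-\sqrt{\log y}))$ starters up to $y$.

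\begin{lemma}\label{counts}
Uniformly for $d\ge1$ and $X\ge2$, we have
\begin{equation}\label{upper}
\#\{n\le X:n\in\cC,\ d\mid n\}\ll\frac{X\log 2d}{d\log X}.
\end{equation}
Moreover, the limit $C_\cA(d)$ exists for each $d$.
\end{lemma}

\begin{proof}
The bound is trivial for $d>\sqrt X$. If $dk\in\cC$, then $p\le d^2\theta(k_{<p})$ for all $p\mid k$. By \cite[Proposition 1]{PW}, there are $O(y\log(2d)/\log 2y)$ such $k\le y$. This gives \eqref{upper}.

For practical and $t$-dense numbers, the existence of $C_\cA(d)$ is part of \cite[Corollary 3]{W2}. In the $\varphi$-practical case, fix a starter $m$ and put $y=\max(d,m)$. For $n\in\cG_m$, there are finitely many possible values $m'$ of $n_{\le y}$, and $m'$ determines whether $d\mid n$. The $n$ with a given $m'$ form the set $\cG_{m'}$ with the disjoint subsets $\cG_{m'p}$ removed, where $P(m')<p\le\min(y,m'+2)$. Hence the required limit exists within $\cG_m$. We may sum over starters by \eqref{upper} and dominated convergence.
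\end{proof}

It follows that $\rho_\cA(s)\ll\tau(s)\log2s$. Since $|c_s(h)|\le|h|$, the series for $\fS$ converges absolutely.

Let $\cA_y$ be the set of $n\in\cC$ such that $n_{\le y}\in\cA$ and $n/n_{\le y}$ is squarefree. By \eqref{grow}, we have $\cA_y\subset\cA$.

\begin{lemma}\label{Ay}
If $y\ge\exp(L^\varepsilon)$ for a fixed $\varepsilon>0$, then $\cA\setminus\cA_y$ is negligible.
\end{lemma}

\begin{proof}
An element of $\cA\setminus\cA_y$ is divisible by the square of a prime exceeding $y$, or by a starter exceeding $y$. The reciprocals of these divisors have sum $O(L^{-A})$ for every $A$.
\end{proof}

We will also use the estimate \cite[Theorem 07]{HT}
\begin{equation}\label{smoothpart}
\#\{n\le X:n_{\le y}\ge T\}\ll X\exp\Bigl(-c\frac{\log T}{\log y}\Bigr)\qquad(X\ge T\ge y\ge2),
\end{equation}
where $c>0$ is absolute. The next lemma is a standard device for separating variables.

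\begin{lemma}\label{separate}
Let $F_1$ and $F_2$ take values in $[-\infty,\infty]$, and suppose that $F_1$ takes at most $N$ values. Then
$$\one[F_1(a)\le F_2(r)]=\sum_j\lambda_j\gamma_j(a)f_j(r),$$
where $|\gamma_j|,|f_j|\le1$ and $\sum_j|\lambda_j|\ll\log 2N$.
\end{lemma}

\begin{proof}
Replace each of $F_1(a)$ and $F_2(r)$ by the number of values of $F_1$ not exceeding it. The inequality now says that $F_2(r)-F_1(a)$ lies in $\{0,\dots,N\}$ modulo $2N+1$. Expand this condition in additive characters.
\end{proof}

Let $\nu_d(m,r)$ be the proportion of the reduced classes $u$ modulo $d$ for which $um\equiv r\pmod d$. Then
\begin{equation}\label{nu}
\nu_d(m,r)=\frac{\one[(m,d)=(r,d)]}{\varphi(d/(r,d))}=\frac1d\sum_{s\mid d}\frac{c_s(m)c_s(r)}{\varphi(s)}.
\end{equation}
Put $W_1=X^{1/2}\exp(-\frac12L^{1/2})$.

\begin{lemma}\label{BV}
Let $M,Z\ge w$ with $MZ\ll X$, let $|\alpha_m|\le1$, and let $I\subset(Z,2Z]$ be an interval. Then
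$$\sum_{d\le W_1}\Bigl|\sum_{m\le M}\sum_{z\in I}\alpha_m\bigl(\one[mz\equiv h\ (\mathrm{mod}\ d)]-\nu_d(m,h)\bigr)\Bigr|$$
is negligible.
\end{lemma}

\begin{proof}
Fix the value of $(h,d)$. It must divide $m$, and we divide it out of $m$, $h$ and $d$. The claim is then the Bombieri--Vinogradov theorem for convolutions \cite[Theorem 17.4]{IK}, whose hypothesis holds for the primes by the Siegel--Walfisz theorem. The main term there omits the primes $z\mid d$, whose total contribution is $O(XL^2/w)$.
\end{proof}

The following form of the prime number theorem is a standard consequence of Siegel's theorem and the Vinogradov--Korobov zero-free region for Dirichlet $L$-functions \cite[Chapter 9]{Mon}.

\begin{lemma}\label{VK}
Fix $A$. If $w\le Z\le X$, $I\subset(Z,2Z]$ is an interval, $s\le L^A$, $(r,s)=1$ and $|t|\le X^2$, then
$$\sum_{\substack{z\in I\\ z\equiv r\ (\mathrm{mod}\ s)}}z^{it}=\frac1{\varphi(s)}\int_I\frac{y^{it}}{\log y}\,dy+O(ZL^{-A}).$$
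\end{lemma}

Finally, we record a form of the matrix Chernoff inequality \cite[Theorem 1.1]{Tro}.

\begin{lemma}[Tropp]\label{chernoff}
Let $H_j$ be finitely many independent random positive semidefinite $N\times N$ matrices with $\|H_j\|\le R$. For every $\lambda>0$, outside an event of probability at most $Ne^{-\lambda}$, we have
$$\Bigl\|\sum_jH_j\Bigr\|\le e^2\Bigl\|\sum_j\mathbb EH_j\Bigr\|+\lambda R.$$
\end{lemma}

\section{Key lemma}

Fix an integer $K\ge2$. For $1\le i\le K$, put
$$y_i=\exp\bigl(L^{(K+i-1)/(1000K)}\bigr),\qquad y_i'=\exp\bigl(L^{(K+i)/(1000K)}\bigr).$$
Put also $y_{K+1}=\exp(L^{1/10})$ and $y'_{K+1}=\exp(L^{1/8})$. Let $\cP_i$ be the set of primes in $(y_i,y_i']$. We call the primes in $\cP_1,\dots,\cP_K$ \textit{small} and those in $\cP_{K+1}$ \textit{large}. A \textit{mark} is a product $p_1\cdots p_{K+1}$ with $p_i\in\cP_i$.

\begin{lemma}\label{key}
Let $B$ be sufficiently large in terms of $K$, and let $C$ be any constant. Let $w\le Z\le W$ and $M=X/Z$, and let $I\subset(Z,2Z]$ be an interval. Suppose that the real sequence $(\alpha_m)$ is supported on $[M,2M]$, that $\sum\alpha_m^2\ll M$ and $\alpha_m\ll L^C$, and that
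\begin{equation}\label{orth}
\sum_{m\le y,\ s\mid m}\alpha_m\ll ML^{-B}\qquad\hbox{for all $y$ and all $s\le L^B$.}
\end{equation}
Then, for all complex functions $\gamma$ and $f$ bounded by $1$, with $\gamma$ supported on marks,
$$\sum_m\sum_{z\in I}\alpha_m\sum_{ar=mz+h}\gamma(a)f(r)\ll XL^{2-K/80}.$$
\end{lemma}

We first reduce Lemma \ref{key} to a statement about a determinant equation, and then prove three auxiliary lemmas. Put
$$G(n)=\sum_{mz=n,\ z\in I}\alpha_m,\qquad G^*(n)=\sum_{mz=n,\ z\in I}|\alpha_m|.$$
These are supported on $[X,4X]$, and we have $G^*(n)\le L^{O(1)}$ and $\sum G^*(n)^2\ll XL$.

Write each mark as $uq$ with $q$ large. At the cost of a factor $O(L^{1/4})$, we may suppose that $u\in(U,2U]$ and $q\in(V,2V]$. Put
$$Y=UV,\qquad J=\lfloor L^{1/20}\rfloor,\qquad D=\exp(L^{3/50}),\qquad Q=L^{12K}.$$
Then $U\le D$ and $L^{1/10}\ll\log Y\ll L^{1/8}$. In particular, $D$ and all fixed powers of $L$ are $Y^{o(1)}$. By Cauchy's inequality, it suffices to show that
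\begin{equation}\label{square}
\sum_r\Bigl|\sum_a\gamma(a)G(ar-h)\Bigr|^2\ll XYL^3J^{-K/2}.
\end{equation}

Expand the square as a sum over marks $a$ and $b$. There are $O(Y^2/y_1)$ pairs with $(a,b)>1$, and they contribute at most $XYL^{O(1)}/y_1$. Color the small and large primes red or blue independently at random. The probability that $b$ is entirely red and $a$ is entirely blue is $4^{-K-1}$ if $(a,b)=1$, and is $0$ otherwise. We may therefore fix a coloring and sum only over red $b$ and blue $a$.

For coprime $a$ and $b$, the pairs $(n,n')=(ar-h,br-h)$ are exactly the solutions of $bn-an'=h(a-b)$. For a function $\phi$ on $\Z$, put
$$\Sigma(\phi)=\sum_{a\ \mathrm{blue}}\ \sum_{b\ \mathrm{red}}\ \sum_{n,n'}\gamma(b)\overline{\gamma(a)}\,G(n)G(n')\,\phi\bigl(bn-an'-h(a-b)\bigr).$$
We must bound $\Sigma(\delta)$, where $\delta$ is the indicator function of $0$. Fix a smooth function $\psi$ supported on $[-1,1]$ with $\int\psi=1$. We write $\delta=\kappa_0+\kappa$, where
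$$\kappa_0(j)=\frac{Q^2}{Y}\psi\Bigl(\frac{Q^2j}{Y}\Bigr)\sum_{s\le Q}c_s(j).$$
Thus $\kappa_0(j)\ll Q^4/Y$ and $\sum_j|\kappa(j)|\ll Q^2$. For given $a$ and $b$, the condition $bn-an'\ll Y$ allows $O(1)$ values of $n'$ for each $n$, and conversely. It follows that
\begin{equation}\label{trivial}
\hbox{the terms of $\Sigma(\kappa)$ have total absolute value at most $XYL^{O(1)}$.}
\end{equation}

\begin{lemma}\label{major}
If $B$ is sufficiently large in terms of $K$, then $\Sigma(\kappa_0)\ll XYL^{-K}$.
\end{lemma}

\begin{proof}
Fix $s\le Q$ and the classes of $a,b,n,n'$ modulo $s$, so that the Ramanujan sum is constant. It suffices to show that, for any given $A$ and for $B$ large in terms of $A$ and $K$, the sum over these classes satisfies
$$\sum\gamma(b)\overline{\gamma(a)}\,G(n)G(n')\,\psi\Bigl(\frac{Q^2}{Y}\bigl(bn-an'-h(a-b)\bigr)\Bigr)\ll XY^2L^{-A}.$$
Cut the ranges of $a$, of $b$, and of the two factors of $n'$ into intervals of ratio $1+\eta$, where $\eta=L^{-A-1}Q^{-2}$. Put $\omega=\log(bn/an')$. For each of the resulting boxes there are constants $N_0\asymp XY$ and $j_0\ll Y$ such that
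$$bn-an'-h(a-b)=N_0\omega-j_0+O(\eta Y)\qquad\hbox{whenever }\omega\ll1/X.$$
We replace the weight by $\psi(Q^2(N_0\omega-j_0)/Y)$. Both weights vanish unless $\omega\ll1/X$, so the total error is $\ll\eta Q^2Y^2\sum G^*(n)^2\ll XY^2L^{-A}$.

The new weight equals $\int\chi(t)e^{it\omega}\,dt$, where
$$\chi(t)\ll_j(XQ^2)^{-1}\bigl(1+|t|/(XQ^2)\bigr)^{-j}\qquad\hbox{for every $j$.}$$
The number of boxes is a power of $L$ depending only on $A$ and $K$. By Cauchy's inequality, it is now enough to prove that, for any given $A_1\ge1$ and for $B$ large,
\begin{equation}\label{dirichlet}
\int|\chi(t)|\,|\Gamma(t)H(t)|^2\,dt\ll XY^2L^{-A_1}.
\end{equation}
Here $\Gamma(t)=\sum\gamma(b)b^{it}$ is a sum over some set of marks in $(Y,4Y]$, and
$$H(t)=\sum_{\substack{m\in I_1,\ z\in I_2\\ mz\equiv r\ (\mathrm{mod}\ s)}}\alpha_m(mz)^{it}$$
for some class $r$ and some intervals $I_1\subset[M,2M]$ and $I_2\subset I$.

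The range $|t|>X^{11/10}$ may be discarded because of the decay of $\chi$. The mean value theorem for Dirichlet polynomials gives $\int|\chi||H|^2\ll XL$. So we need only consider
$$\cE=\{t:|t|\le X^{11/10},\ |\Gamma(t)|>YL^{-A_1}\},$$
and it suffices to show that $\int_\cE|H|^2\ll X^2L^{-A_1}$. Let $k=\lceil2L/\log Y\rceil\ll L^{9/10}$. The polynomial $\Gamma^k$ has length $(4Y)^k\ge X^2$, and its coefficients are bounded by $((K+1)k)!$. The mean value theorem therefore shows that $\cE$ has measure
$$|\cE|\ll(4L^{A_1})^{2k}\,((K+1)k)!^{\,2}=X^{o(1)}.$$

For reduced classes $r'$ modulo $s$, let $H_{r'}(t)$ be the sum of $\alpha_mm^{it}$ over the $m\in I_1$ with $mr'\equiv r\pmod s$. By Lemma \ref{VK}, for any $A_2$,
\begin{equation}\label{Hsplit}
H(t)=\int_{I_2}\frac{y^{it}}{\log y}\,dy\sum_{m\in I_1}\alpha_m\nu_s(m,r)m^{it}+O\Bigl(ZL^{-A_2}\sum_{r'}|H_{r'}(t)|\Bigr).
\end{equation}
The integral is $O(Z/(1+|t|))$. By \eqref{nu}, M\"obius inversion, \eqref{orth} and partial summation, the sum over $m$ is $\ll M\min\{1,Q(1+|t|)L^{-B}\}$. Hence the squared modulus of the first term in \eqref{Hsplit} has integral $O(X^2QL^{-B})$ over $\R$.

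For the second term, we use the Kusmin--Landau inequality and van der Corput's third derivative test. Since $M\ge X^{1/2}$, they give, for $|t|\le2X^{11/10}$,
$$\sum_{M\le m\le2M}m^{it}\ll\frac M{1+|t|}+M^{1/2}|t|^{1/6}+M^{5/6}\ll\frac M{1+|t|}+MX^{-1/20}.$$
By duality, as in the Hal\'asz--Montgomery inequality,
$$\int_\cE|H_{r'}(t)|^2dt\le\sum_m\alpha_m^2\cdot\sup_{t\in\cE}\int_\cE\Bigl|\sum_{M\le m\le2M}m^{i(t-t')}\Bigr|\,dt'\ll M^2L.$$
Thus $\int_\cE|H|^2\ll X^2(QL^{-B}+Q^2L^{1-2A_2})$. Taking $A_2$ and $B$ large proves \eqref{dirichlet}.
\end{proof}

We now define the matrices that control $\Sigma(\kappa)$. Let $\cD_j$ be the set of squarefree integers composed of exactly $j$ primes from each of $\cP_1,\dots,\cP_K$. All members of $\cD_J$ and $\cD_{J+1}$ are at most $D$. A \textit{point} is a primitive vector $\x=(x_1,x_2)\in\Z^2$ with $x_2$ a prime in $(Z,2Z]$, and its \textit{slope} is $x_1/x_2$. A \textit{state} is a triple $(\x,\ell,q)$, where $\x$ is a point, $\ell\in\cD_{J+1}$ divides $x_1$, and $q\in(V,2V]$ is a large prime. The state is \textit{active} if $q\mid x_1$.

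Let $T$ be the following matrix. Its rows are the states $(\x,\ell,q)$ with $q$ red, and its columns are the states $(\x',\ell',q')$ with $q'$ blue. An entry is zero unless $\ell=du$ and $\ell'=dv$, where $d\in\cD_J$, $u$ is red and $v$ is blue. In that case $d=(\ell,\ell')$, and the entry is
$$\frac{\sqrt{uv}}{2U}\,\gamma(uq)\overline{\gamma(vq')}\ \kappa\Bigl(\frac{\det(\x,\x')}{d}-h(vq'-uq)\Bigr).$$
If this is nonzero, then the slopes of $\x$ and $\x'$ differ by $O(dY/Z^2)$.

Put $\Delta=Y^{11/10}/Z^2$. For real $\xi$, let $T_\xi$ be the restriction of $T$ to the states with slope in the window $[\xi,\xi+\Delta]$. Let $T_\xi^{\rm act}$ be its further restriction to active states. Distinct points have slopes at least $1/(4Z^2)$ apart, so a window contains $O(Y^{11/10})$ points and $Y^{O(1)}$ states. Its points lie in the parallelogram
$$\cK_\xi=\{(x_1,x_2)\in\R^2:|x_2|\le2Z,\ |x_1-\xi x_2|\le4Z\Delta\}.$$

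We call $\xi$ \textit{regular} if $Y^{-3/5}\cK_\xi$ contains no nonzero integer vector. This property depends only on $\xi$ modulo $1$. If $\xi$ is irregular, then $\|\xi x_2\|\le4Z\Delta Y^{-3/5}$ for some integer $1\le x_2\le2ZY^{-3/5}$. Hence
\begin{equation}\label{irregular}
\hbox{the irregular $\xi\in[0,1)$ have measure $O(Y^{-1/10})$.}
\end{equation}
We call $\xi$ \textit{tame} if no point in the window has $x_1$ divisible by more than $L^2$ small primes. Let $\Omega$ denote the diagonal matrix, acting on rows or on columns, whose entry at $(\x,\ell,q)$ is $q^{-1/2}$.

\begin{lemma}\label{averaged}
If $\xi$ is regular and tame, then $\|\Omega T_\xi\Omega\|\ll1$.
\end{lemma}

\begin{proof}
Split $\Omega T_\xi\Omega$ into pieces according to the value of $d$. Each row and each column occurs in at most $(J+1)^K$ pieces. It therefore suffices to show that each piece has norm $O(L^{1-K})$.

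Fix $d$, and cut the window into intervals of length $dY/Z^2$. Each interval is joined by nonzero entries to $O(1)$ others. So we may suppose that all slopes are within $O(dY/Z^2)$ of some $\xi_1$ in the window. The points then lie in the lattice $\Lambda=d\Z\times\Z$ and in a parallelogram
$$\cK'=\{|x_2|\le2Z,\ |x_1-\xi_1x_2|\le C_1dY/Z\}\subset\cK_\xi,$$
where $C_1$ is a constant. The successive minima of $\cK'$ with respect to $\Lambda$ satisfy $\lambda_1\lambda_2\asymp1/Y$ by Minkowski's theorem, and $\lambda_1\ge Y^{-3/5}$ by regularity. In a reduced basis of $\Lambda$, the members of $\Lambda\cap\cK'$ thus have coordinates $(n_1,n_2)$ with
\begin{equation}\label{box}
|n_i|\le H_i,\qquad H_1H_2\asymp Y,\qquad Y^{2/5}\ll H_2\le H_1\ll Y^{3/5}.
\end{equation}

Let $N(\beta)$ be the norm of the matrix $(e(\beta\det(\x,\x')/d))$ indexed by these points. We have $\det(\x,\x')/d=\pm(n_1n_2'-n_2n_1')$. So, up to transposition and the order of its columns, this is a submatrix of the tensor product of $(e(\beta n_1n_2'))$ with its adjoint. By Schur's test,
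$$N(\beta)\ll\sum_{|n|\le2H_1}\min\bigl(H_2,\|n\beta\|^{-1}\bigr)\ll Y.$$
Let $\fM(S)\subset\R/\Z$ be the union of the arcs $|\beta-r/s|\le S/(sY)$ with $s\le S$ and $(r,s)=1$. If $S\le Y^{1/10}$ and $\beta\notin\fM(S)$, then Dirichlet's theorem gives a reduced fraction $r/s$ with $S<s\le Y/S$ and $|\beta-r/s|\le s^{-2}$. The usual estimate for the last sum then gives
\begin{equation}\label{Nbeta}
N(\beta)\ll(H_1/s+1)(H_2+s\log2s)\ll LY/S.
\end{equation}

Put $\hat\kappa(\beta)=\sum_j\kappa(j)e(-\beta j)$. By Poisson summation,
$$\hat\kappa(\beta)=1-\sum_{s\le Q}\ \sum_{r\in\Z,\ (r,s)=1}\hat\psi\Bigl(\frac Y{Q^2}\Bigl(\beta-\frac rs\Bigr)\Bigr),$$
where $\hat\psi$ is the Fourier transform of $\psi$. The fractions are at least $Q^{-2}$ apart. Hence $\hat\kappa\ll1$ everywhere, and $\hat\kappa\ll1/Q$ on $\fM(Q)$. Together with \eqref{Nbeta}, this lets us partition $\R/\Z$ into sets $\mathfrak A_S\subset\fM(2S)$, for $S=2^jQ\le Y^{1/10}$ with $j\ge0$, and one remaining set, in such a way that
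\begin{equation}\label{pieces}
|\hat\kappa(\beta)|N(\beta)\ll\begin{cases}LY/S&\hbox{on }\mathfrak A_S,\\ LY^{9/10}&\hbox{on the remaining set.}\end{cases}
\end{equation}

Let $\phi$ and $\phi'$ be unit vectors indexed by the rows and columns. Put
$$F_\beta(\x)=\sum_{u\ \mathrm{red}}\sum_q\phi(\x,du,q)\sqrt{\frac u{2Uq}}\,\gamma(uq)\,e(\beta huq).$$
Define $F'_\beta$ in the same way from $\phi'$, using blue $v$, $\overline\gamma$ and $e(-\beta hvq')$. By Fourier inversion, the bilinear form of our piece at $\phi,\phi'$ has modulus at most
\begin{equation}\label{form}
\int_0^1|\hat\kappa(\beta)|\,N(\beta)\,\|F_\beta\|\,\|F'_\beta\|\,d\beta.
\end{equation}
Since $\xi$ is tame, at most $L^{2K}$ values of $u$ occur for each $\x$. Suppose that, for every $u$, the map $\beta\mapsto hu\beta$ of $\R/\Z$ is at most $\mu_0$-to-one on a set $\mathfrak A$. Then Cauchy's inequality in $u$, a change of variable and Parseval's identity in $q$ give
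\begin{equation}\label{parseval}
\int_{\mathfrak A}\|F_\beta\|^2\,d\beta\ll L^{2K}\mu_0/Y.
\end{equation}
The same holds for $F'_\beta$. We may always take $\mu_0\ll U$, so the remaining set contributes at most $Y^{-1/10+o(1)}$ to \eqref{form}.

Now consider any family of arcs of $\fM(2S)$. Since $US^3=o(Y)$, multiplication by $hu$ is injective on each arc, and the images of two arcs meet only if their centers have the same image. If this image has denominator $s_0$, then the center has denominator $s=s_0k$, where $k=(s,hu)$. For each such $s$ there are at most $k$ possible centers. As $\tau(|h|u)\ll1$, the multiplicity on the family is $\ll\max_s(s,u)$, where $s$ runs over its denominators.

Split the arcs into two families, according to whether the product of the red primes dividing $s$ is at most $\sqrt{2S}$. If it is not, then the product of the blue primes dividing $s$ is at most $\sqrt{2S}$. On each family, therefore, \eqref{parseval} holds with $\mu_0\ll S^{1/2}$ for one of $F_\beta,F'_\beta$ and with $\mu_0\ll S$ for the other. By \eqref{pieces}, the set $\mathfrak A_S$ contributes $O(L^{2K+1}S^{-1/4})$ to \eqref{form}. Summing over $S$ gives $O(L^{2K+1}Q^{-1/4})=O(L^{1-K})$.
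\end{proof}

\begin{lemma}\label{active}
Fix $A$. Let $\xi$ be regular, and let $N\ge\exp(L^{1/2})$ be an integer. For all but $O(NY^{-A})$ integers $k\in[0,N)$, we have
$$\|T^{\rm act}_{\xi+k}\|\ll L^2J^{K/2}.$$
\end{lemma}

\begin{proof}
The shear $(x_1,x_2)\mapsto(x_1+kx_2,x_2)$ carries the points in the window at $\xi$ to those in the window at $\xi+k$, and it preserves determinants. Thus $T^{\rm act}_{\xi+k}$ depends on $k$ only through the conditions $\ell q\mid x_1+kx_2$ that select its rows and columns.

We first let $k$ be uniformly distributed modulo the product of all small and large primes. For a fixed point $\x$, the events $p\mid x_1+kx_2$ are independent and have probability $1/p$. The reciprocals of the small primes have sum $O(\log L)$, so $\xi+k$ fails to be tame with probability $O(e^{-L^2})$. Condition on the classes of $k$ modulo the small primes, and suppose that $\xi+k$ is tame. After translating $\xi$ by an integer, we may assume that these classes are all $0$.

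For a large prime $q$ and a class $c$ modulo $q$, let $\Pi_{q,c}$ be the coordinate projection onto the states $(\x,\ell,q)$ with $x_1+cx_2\equiv0\pmod q$. The norm to be bounded is $\|\Pi T_\xi\Pi'\|$, where
$$\Pi=\sum_{q\ \mathrm{red}}\Pi_{q,k},\qquad\Pi'=\sum_{q'\ \mathrm{blue}}\Pi_{q',k}.$$
All of the summands are independent, and each of the two sums has expectation $\Omega^2$. For any fixed matrix $H$ with $Y^{O(1)}$ columns, Lemma \ref{chernoff} applied to the matrices $H^*\Pi_{q,k}H$ gives
$$\|\Pi H\|^2\ll\|\Omega H\|^2+L^2\max_{q,c}\|\Pi_{q,c}H\|^2$$
outside an event of probability $Y^{O(1)}e^{-L^2}$. We apply this to $H=T_\xi\Pi'$, conditionally on $\Pi'$. We then apply the corresponding bound for $\Pi'$ to $\Omega T_\xi$ and to every $\Pi_{q,c}T_\xi$. Outside an event of probability $Y^{O(1)}e^{-L^2}$, we obtain
\begin{align}\label{sampled}
\|\Pi T_\xi\Pi'\|^2\ll{}&\|\Omega T_\xi\Omega\|^2+L^2\max\|\Pi_{q,c}T_\xi\Omega\|^2\\
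\notag&+L^2\max\|\Omega T_\xi\Pi_{q',c'}\|^2+L^4\max\|\Pi_{q,c}T_\xi\Pi_{q',c'}\|^2.
\end{align}

The first term is $O(1)$ by Lemma \ref{averaged}. For the others, write $T_\xi=T^1-T^0$, corresponding to $\kappa=\delta-\kappa_0$. Fix a row $(\x,\ell,q)$ of $T^i$. Let $S_1$ be the sum of the moduli of its entries in the columns selected by a given $\Pi_{q',c'}$. Let $S_2$ be the sum of the moduli of all its entries, each divided by the prime $q'$ of its column. We claim that
\begin{equation}\label{rowsums}
S_1\le1,\ \ S_2\ll J^K\ \ \hbox{for }T^1;\qquad S_1\ll Y^{-4/5},\ \ S_2\ll Y^{1/5}\ \ \hbox{for }T^0.
\end{equation}

A nonzero entry of $T^1$ requires
\begin{equation}\label{edge}
x_1x_2'-x_1'x_2=h(\ell'q'-\ell q).
\end{equation}
If $x_1'+c'x_2'\equiv0\pmod{q'}$, then $(x_1+c'x_2)x_2'\equiv-h\ell q\pmod{q'}$. The right side is a unit, so $\x'$ is determined modulo $q'$. If $\x'$ and $\x''$ are two such points, then $(\x'-\x'')/q'$ is an integer vector in $(2/q')\cK_\xi\subset Y^{-3/5}\cK_\xi$. Regularity forces $\x'=\x''$, and \eqref{edge} then determines $\ell'$. So $S_1\le1$.

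To bound $S_2$, choose $d\mid\ell$ in $O(J^K)$ ways and $v$ in $O(U)$ ways. We have $v\mid x_1'/d$, and \eqref{edge} gives $(x_1/d)x_2'\equiv-huq\pmod v$. The right side is again a unit, so $\x'$ lies in a single class of $\Lambda/v\Lambda$. By \eqref{box}, with $\xi_1$ the slope of $\x$, there are $O(Y/U^2)$ possibilities for $\x'$. Each of them determines $q'$. Hence $S_2\ll J^KY/(UV)=J^K$.

The entries of $T^0$ are $O(Q^4/Y)$, and there are at most $D$ choices of $\ell'$. The window contains $O(Y^{11/10})$ points, which gives the bound for $S_2$. Two distinct points selected by $\Pi_{q',c'}$ have a nonzero determinant divisible by $q'$. So there are only $O(Y^{11/10}/V)$ of these, which gives the bound for $S_1$.

This proves \eqref{rowsums}. By symmetry, the same bounds hold with rows and columns interchanged. By Schur's test, the squared norms of $\Pi_{q,c}T^i\Omega$ and $\Omega T^i\Pi_{q',c'}$ are at most the product of the bounds for $S_1$ and $S_2$. Likewise, the norm of $\Pi_{q,c}T^i\Pi_{q',c'}$ is at most the bound for $S_1$. So the right side of \eqref{sampled} is $O(L^4J^K)$. We have shown that, for some $\lambda\asymp L^2J^{K/2}$,
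$$\mathrm{Prob}\bigl(\|T^{\rm act}_{\xi+k}\|>\lambda\bigr)\le Y^{O(1)}e^{-L^2}.$$

It remains to pass from a full period to $[0,N)$. Put $R=\lceil L^{1/5}\rceil$ and
$$\Theta(k)=\mathrm{tr}\Bigl(\bigl(T^{\rm act}_{\xi+k}(T^{\rm act}_{\xi+k})^*\bigr)^R\Bigr)\ge\|T^{\rm act}_{\xi+k}\|^{2R}.$$
We always have $\Theta(k)\le Y^{O(R)}=\exp(O(L^{13/40}))$. So the mean of $\Theta$ over a full period is at most $Y^{O(1)}\lambda^{2R}$. On the other hand, expand the trace over closed paths of triples $(\x,\ell,q)$ with $\x$ in the window at $\xi$. This writes $\Theta(k)$ as a sum of $Y^{O(R)}$ terms, each a constant of size $O(1)^R$ times the indicator function of a residue class. The mean of $\Theta$ over $[0,N)$ therefore differs from its full mean by at most $Y^{O(R)}/N=o(1)$. By Markov's inequality, the proportion of $k\in[0,N)$ with $\|T^{\rm act}_{\xi+k}\|>e\lambda$ is at most $Y^{O(1)}e^{-2R}\ll Y^{-A}$.
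\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
By \eqref{square} and Lemma \ref{major}, it remains to prove that $\Sigma(\kappa)\ll XYL^3J^{-K/2}$. In $\Sigma(\kappa)$, write
$$n=mz',\qquad n'=m'z,\qquad b=uq,\qquad a=vq'.$$
If $z\mid m$ or $z'\mid m'$, then $bn-an'$ is divisible by a prime exceeding $Z$. Being $O(Y)$, it must vanish. There are $O(XY)$ quadruples with $bn=an'$, and for them $\kappa(-h(a-b))\ll Q^4/Y$. These terms contribute at most $XL^{O(1)}$, and we discard them.

Next we pad each term with a factor $d\in\cD_J$ coprime to $uv$. Put $E_j=\sum_{d\in\cD_j}1/d$, so that $E_J\ge1/D$. Let $e_j$ be the $j$th elementary symmetric function of the numbers $1/p$ with $p\in\cP_i$, for a given $i\le K$. Then $e_1\asymp\log L$, and we have $(J+1)e_{J+1}\le e_1e_J$ and $Je_J\ge(e_1-J/y_1)e_{J-1}\ge e_{J-1}$. It follows that
\begin{equation}\label{pads}
E_{J+1}\ll LJ^{-K}E_J,\qquad\sum_{\substack{d\in\cD_J\\ (d,uv)=1}}\frac1d=E_J\bigl(1+O(J/y_1)\bigr).
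\end{equation}

To each padded term we attach the active states $(\x,\ell,q)$ and $(\x',\ell',q')$ given by
$$\x=(dbm,z),\quad\ell=du,\qquad\x'=(dam',z'),\quad\ell'=dv.$$
The padded term can be recovered from these two states. We have $\det(\x,\x')/d=bn-an'$ and $1/d=\sqrt{uv}/\sqrt{\ell\ell'}$. If the term is nonzero, then the set of $\xi$ whose window contains both states has measure $\Delta(1+O(DY^{-1/10}))$. This set lies in $[0,N]$, where
$$N=\lceil4DVM/Z\rceil\ge X/Z^2\ge\exp(2L^{1/2}).$$

Let $\Phi_\xi$ and $\Phi'_\xi$ be the vectors, indexed by the rows and columns of $T^{\rm act}_\xi$, whose entry at $(\x,\ell,q)$ is $\ell^{-1/2}\alpha_{x_1/(\ell q)}\one[x_2\in I]$. By \eqref{trivial} and \eqref{pads},
\begin{equation}\label{integral}
\Sigma(\kappa)=\frac{2U}{E_J\Delta}\int_0^N\Phi_\xi^{\mathsf T}\,T^{\rm act}_\xi\,\Phi'_\xi\,d\xi+O(XYL^{-K}).
\end{equation}
Each state belongs to the window for a set of $\xi$ of measure $\Delta$. Hence
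$$\frac1\Delta\int_0^N\bigl(\|\Phi_\xi\|^2+\|\Phi'_\xi\|^2\bigr)\,d\xi\ll E_{J+1}VZ\sum_m\alpha_m^2\ll E_JVXLJ^{-K}.$$
So the $\xi$ for which the bound of Lemma \ref{active} holds contribute $O(XYL^3J^{-K/2})$ to \eqref{integral}.

For the other $\xi$, note that $UN/(E_J\Delta)\le XY^{-1/10+o(1)}$ and that the integrand is at most $Y^{O(1)}$. By Lemma \ref{active} with $A$ large, the remaining regular $\xi$ contribute $O(X)$.

Finally, fix an irregular $\xi\in[0,1)$, and sum the moduli of the entries of $T^{\rm act}_{\xi+k}$ over $0\le k<N$. After undoing the shear, there are $O(Y^{11/10}D^2V^2)$ choices of $\x,\ell,\ell',q,q'$. The value of $\det(\x,\x')$ determines $\x'$, since $\x$ is primitive and $x_2,x_2'\in(Z,2Z]$. The sum over $\x'$ therefore costs a factor $\sum_j|\kappa(j)|\ll Q^2$. Both states are active for only $O(N/V^2)$ values of $k$. So the total is at most $NY^{11/10+o(1)}$. By \eqref{irregular}, the irregular $\xi$ contribute at most $XY^{9/10+o(1)}$ to \eqref{integral}.
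\end{proof}

\section{Proof of Theorem \ref{main}}

We begin by constructing a model for the event $n+h\in\cA$. For $m\in\cA$, let $I_m=(\max\{w,P(m)\},\theta(m)]$, and put
$$\cA'=\{mz:m\in\cA,\ z\in I_m\}.$$
Each member of $\cA'$ has only one such representation. We have $\cA'\subset\cA$ by \eqref{grow}, and $\cA'$ contains every $n\in\cA_w$ with $P(n)>w$. So $\cA\setminus\cA'$ is negligible, by Lemma \ref{Ay} and \eqref{smoothpart}.

Let $S_0=\exp(L^{1/2})$. For $y$ and $n$ in $[X,3X]$, define
$$f_m(y)=\frac{\one[y/m\in I_m]}{m\log(y/m)},\qquad\rho_s(y)=\sum_{m\in\cA}f_m(y)c_s(m),$$
$$\Psi(n)=\sum_{s\le S_0}\frac{c_s(h)c_s(n)\rho_s(n)}{\varphi(s)^2},\qquad E(n)=\one[n+h\in\cA']-\Psi(n),$$
where $f_m(y)=0$ if $y/m\notin I_m$. Since $|c_s(m)|\le(s,m)$,
\begin{equation}\label{variation}
\hbox{$\rho_s$ has supremum norm and total variation $O(\tau(s)L)$.}
\end{equation}
In particular, $E(n)\ll L^2$. The next two lemmas give Type I and Type II estimates for $E$.

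\begin{lemma}\label{typeI}
The sum
$$\sum_{d\le W_1}\ \max_{X\le y\le3X}\Bigl|\sum_{X<n\le y,\ d\mid n}E(n)\Bigr|$$
is negligible.
\end{lemma}

\begin{proof}
Restricting $y$ to a grid of spacing $XL^{-A}$ costs $O(XL^{3-A})$, so it suffices to treat a single $y$ independent of $d$. Up to $O(1)$, the first part of $E$ contributes the number of pairs $m\in\cA$, $z\in I_m\cap(X/m,y/m]$ with $mz\equiv h\pmod d$. Here $m\gg X^{1/3}$, because $z\le\theta(m)$.

Cut the range of $z$ into intervals of ratio $1+\eta$, where $\eta=L^{-A}$. For each $m$, at most two of them meet $I_m\cap(X/m,y/m]$ without lying inside it. These account for $O(\eta XL)$ pairs in all. By Cauchy's inequality and the mean square of $\tau$, such pairs contribute $O(\eta^{1/2}XL^2)$ to the sum over $d$. The same bound holds if they are weighted by $\nu_d(m,h)$ instead.

We apply Lemma \ref{BV} to the other pairs, one interval at a time, and then use the prime number theorem and \eqref{nu}. Since $A$ is arbitrary, the count equals
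\begin{equation}\label{APmain}
\sum_{m\in\cA}\nu_d(m,h)\int_X^yf_m=\frac1d\sum_{s\mid d}\frac{c_s(h)}{\varphi(s)}\int_X^y\rho_s,
\end{equation}
up to errors whose moduli have a negligible sum over $d$.

On the other hand,
$$\sum_{n\le y,\ d\mid n}c_s(n)=\one[s\mid d]\frac{\varphi(s)y}d+O(s^2).$$
By \eqref{variation} and partial summation, the contribution of $\Psi$ equals the part of \eqref{APmain} with $s\le S_0$, up to an error $O(S_0^2)$. The terms with $s>S_0$ contribute $O(XL^2S_0^{-1/2})$ to the sum over $d$.
\end{proof}

\begin{lemma}\label{typeII}
For any intervals $I'_m\subset(w,W]$, possibly empty, we have
$$\sum_m\ \sum_{\substack{z\in I'_m\\ X<mz\le2X}}E(mz)\ll XL^{-3}.$$
\end{lemma}

\begin{proof}
Cut the range of $z$ into $O(L^8)$ intervals $I=(Z,(1+L^{-7})Z]$. As in the last proof, the incomplete intervals account for $O(XL^{-6})$ pairs, and so contribute $O(XL^{-4})$. It therefore suffices to show that
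\begin{equation}\label{bilinear}
\sum_m\sum_{z\in I}\alpha_mE(mz)\ll XL^{-11}
\end{equation}
when $\alpha$ is the indicator function of a subset of $[M,2M]$, where $M=X/Z$.

Take $K=3000$, and let $B\ge40$ be as in Lemma \ref{key}. Cut $[M,2M]$ into $\lceil L^{2B}\rceil$ equal intervals. On each of them, let $\alpha^\sharp$ be the orthogonal projection of $\alpha$ onto the span of the functions $\one[s\mid m]$ with $s\le L^B$. The functions $c_s(m)$ with $s\le L^B$ have the same span. On an interval of length $M_1$, their Gram matrix is $M_1\,\mathrm{diag}(\varphi(s))$ up to an error of norm $L^{O(B)}$. Hence the coefficients and the values of $\alpha^\sharp$ are at most $L^{O(B)}$ in modulus. By Lemma \ref{typeI}, applied with $d=sz$, the contribution of $\alpha^\sharp$ to \eqref{bilinear} is negligible.

Put $\alpha^\flat=\alpha-\alpha^\sharp$, so that $\sum(\alpha^\flat_m)^2\ll M$. In \eqref{orth}, complete intervals contribute $0$ to the sum of $\alpha^\flat_m$, and an incomplete interval contributes $O(ML^{-B})$ by Cauchy's inequality. So $\alpha^\flat$ satisfies the hypotheses of Lemma \ref{key}.

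For $s\le S_0$, we have $c_s(mz)=c_s(m)$. We use \eqref{orth}, \eqref{variation} and partial summation when $s\le L^B$. For larger $s$, we use Cauchy's inequality and $\sum_{m\le2M}c_s(m)^2\ll M\varphi(s)$. For each $z$, this gives
$$\sum_m\alpha^\flat_m\Psi(mz)\ll ML^{1-B}\sum_{s\le L^B}\frac{\sigma(s)\tau(s)}{\varphi(s)^2}+ML\sum_{s>L^B}\frac{\tau(s)}{\varphi(s)^{3/2}}\ll ML^{-11}.$$

It remains to bound the sum of $\alpha^\flat_m\one[mz+h\in\cA']$. Let $\cA''$ be the set of $n\in\cA_{y_1}$ with a prime factor in each of $\cP_1,\dots,\cP_{K+1}$. If $n\in\cC$ has no prime factor in $\cP_i$, then either $n_{\le y_i}=n$ or $\theta(n_{\le y_i})>y_i'$. For $n>X^{1/2}$, both cases give $n_{\le y_i}\ge\sqrt{y_i'}$. So $\cA\setminus\cA''$ is negligible, by \eqref{smoothpart} and Lemma \ref{Ay}, and we may replace $\cA'$ by $\cA''$.

Write each $n\in\cA''$ as $ar$, where $a=p_1\cdots p_{K+1}$ and $p_i$ is the least prime factor of $n$ in $\cP_i$. Put $a_i=p_1\cdots p_i$, $a_0=1$ and $y_{K+2}=\infty$. A mark $a$ and an integer $r$ arise in this way if and only if $r_{\le y_1}\in\cA$, the quotient $r/r_{\le y_1}$ is squarefree, and for every $1\le i\le K+1$ we have
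$$p_i+1\le P^-(r/r_{\le y_i}),\qquad\frac{p_i-t_0}{g(a_{i-1})}\le t_1g(r_{\le y_i}),$$
$$g(a_i)\ge\max_{\substack{p\mid r\\ y_i<p\le y_{i+1}}}\frac{p-t_0}{t_1g(r_{<p})}.$$
Here an empty maximum is $0$. The first inequality says that $r$ has no prime factor in $(y_i,p_i]$. Given this, the other two are the conditions $p\le\theta(n_{<p})$ for $p=p_i$ and for the remaining prime factors of $n$ in $(y_i,y_{i+1}]$.

Each inequality compares a function of $a_i$ with a function of $r$. There are at most $\exp(KL^{1/500})$ values of $a_i$ when $i\le K$, and at most $X$ values when $i=K+1$. By Lemma \ref{separate}, the indicator function of $\cA''$ is a linear combination of functions $\sum_{ar=n}\gamma(a)f(r)$ of the kind in Lemma \ref{key}, and the moduli of the coefficients have sum $O(L^{3+3K/500})$. Hence
$$\sum_m\sum_{z\in I}\alpha^\flat_m\one[mz+h\in\cA'']\ll XL^{5+3K/500-K/80}\ll XL^{-14}.$$
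This proves \eqref{bilinear}.
\end{proof}

To evaluate the main term, we need sharper information about $\rho_s$.

\begin{lemma}\label{rho}
Uniformly for $y\in[X,2X]$ and $s\le S_0$, we have $\rho_s(y)\ll\tau(s)s^{3/5}/L$. For each fixed $s$, we have $L\rho_s(y)\to\rho_\cA(s)$ uniformly for $y\in[X,2X]$.
\end{lemma}

\begin{proof}
For $d\le S_0$, let $f^{(d)}$ be the sum of the $f_m$ over the multiples $m\in\cA$ of $d$. Then $\rho_s=\sum_{d\mid s}d\mu(s/d)f^{(d)}$.

If neither endpoint of $mI_m$ lies in $[X,2X]$, then $f_m$ is constant on $[X,2X]$ up to a factor $1+O(L^{-9/10})$. We claim that the reciprocals of the other $m\in\cA$ have sum $O((\log L)/L)$. For those with $mw\in[X,2X]$ or $m\theta(m)\in[X,2X]$, this follows at once from \eqref{upper}. The rest have the form $m'p$, where $p=P(m)$, $m'\in\cC$ and $m'p^2\in[X,2X]$. Since $p\ll m'\log L$, we have $m'\gg X^{1/4}$. By \eqref{upper}, each $p$ contributes $O(1/(pL))$, and the claim follows.

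As $f_m\le1/(mL^{9/10})$, we deduce that
$$f^{(d)}(y)=\frac{1+o(1)}X\int_X^{2X}f^{(d)}+O(L^{-9/5}).$$
By the prime number theorem, the integral differs by a negligible amount from the number of multiples of $d$ in $\cA\cap(X,2X]$. Thus $Lf^{(d)}(y)\to C_\cA(d)$ for fixed $d$. We also have the trivial bound $f^{(d)}\ll L^{1/10}/d$. Together with \eqref{upper}, these give
$$f^{(d)}(y)\ll\frac{\log2d}{dL}+\min\Bigl(L^{-9/5},\frac{L^{1/10}}d\Bigr)\ll\frac1{d^{2/5}L},$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By summing over dyadic ranges, it suffices to prove the formula for $n\in(X,2X]$. All sets of $n$ below are restricted to this range.

If $\cB$ is of practical type, let $\cB^*=\{n\in\cB':P(n)\le W\}$ and $\cN=\cB'\setminus\cB^*$. If $\cB$ is the set of primes, let $\cB^*=\{n:P^-(n)>W\}$ and $\cN=\cB^*\setminus\cB$. In both cases $\cB$ and $\cB^*$ differ only by $\cN$ and a negligible set. Also, every $n\in\cN$ has the form $mz$ with $z>W$, $m\in\cB$ and $W\le m\le2X/W$. The reciprocals of these $m$ have sum $O(L^{-1/2})$, so $\#\cN\ll XL^{-3/2}$.

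We first count the $n\in\cN$ with $n+h\in\cA$. Put $k=(n+h)_{\le w}$, which lies in $\cC$. By \eqref{smoothpart}, we may suppose that $k\le X^{1/10}$. For fixed $m$ and $k$, the prime $z$ lies in at most $|h|$ classes modulo $k$. Moreover, $z(mz+h)$ has no prime factor $p\le w$ with $p\nmid k$. By Brun's sieve, the number of such $z\le2X/m$ is
$$\ll\frac X{mk}\prod_{p\le w,\ p\nmid2hmk}\Bigl(1-\frac2p\Bigr)\ll\frac{X(\log L)^2}{mkL^{9/5}}.$$
By \eqref{upper}, the sum of $1/k$ is $O(\log L)$. So the total is $O(XL^{-23/10}(\log L)^3)$. It follows that the count we want is
\begin{equation}\label{split}
\sum_{n\in\cB^*}\Psi(n)+\sum_{n\in\cB^*}E(n)+o(X/L^2).
\end{equation}

The second sum is $O(XL^{-3})$. If $\cB$ is of practical type, this is immediate from Lemma \ref{typeII}. For the primes, we use Buchstab's identity
$$\one[P^-(n)>W]=\one[P^-(n)>w]-\sum_{\substack{mz=n\\ w<z\le\min\{W,P^-(m)\}}}1.$$
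Lemma \ref{typeII} handles the last term. By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, there are numbers $|\lambda_d|\le1$, supported on $d\le X^{1/10}$, such that
$$\sum_{X<n\le2X}\Bigl|\one[P^-(n)>w]-\sum_{d\mid n}\lambda_d\Bigr|$$
is negligible. So Lemma \ref{typeI} handles the other term.

The first sum in \eqref{split} equals
$$\sum_{s\le S_0}\frac{c_s(h)}{\varphi(s)^2}\sum_{n\in\cB^*}c_s(n)\rho_s(n).$$
For fixed $s$, Lemmas \ref{counts} and \ref{rho} show that the inner sum is $(\rho_\cA(s)\rho_\cB(s)+o(1))X/L^2$. For all $s\le S_0$, we have
$$\sum_{n\in\cB^*}|c_s(n)|\ll\tau(s)\log(2s)\,X/L.$$
This follows from \eqref{upper} when $\cB$ is of practical type, and from $(n,s)=1$ when $\cB$ is the set of primes. By Lemma \ref{rho}, the $s$th term is therefore $O(s^{-6/5}X/L^2)$. Dominated convergence now shows that \eqref{split} equals $(\fS+o(1))X/L^2$.
\end{proof}

\section{Proof of Theorem \ref{positive}}

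We express $\fS$ as a limit of averages of nonnegative local densities. For positive integers $N$, $n$ and $n'$, put
$$\fS_N(n,n')=\sum_{s\mid N}\frac{c_s(h)c_s(n)c_s(n')}{\varphi(s)^2}.$$
By orthogonality, this is $N$ times the proportion of pairs of reduced classes $u,u'$ modulo $N$ with $u'n'-un\equiv h\pmod N$. So it is nonnegative and multiplicative in $N$. By absolute convergence,
\begin{equation}\label{limit}
\fS=\lim_{k\to\infty}\ \lim_{X\to\infty}\frac{L^2}{X^2}\sum_{\substack{n\le X\\ n\in\cB}}\ \sum_{\substack{n'\le X\\ n'\in\cA}}\fS_{k!}(n,n').
\end{equation}

\begin{proof}[Proof of Theorem \ref{positive}]
Consider the pairs $(m,m')$ of integers up to $X$ in which $m'$ is $2$-dense, and $m$ is $2$-dense in cases (i) and (iii) or prime in case (ii). There are $\gg(X/L)^2$ of them. The bound \eqref{upper} also holds for the primes. It shows that the number of pairs for which $mm'$ is divisible by the square of a prime exceeding $y$ is
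$$\ll\frac{X^2}{L^2}\sum_{p>y}\frac{(\log p)^2}{p^2}.$$
It also shows that the number for which $m_{\le y}$ or $m'_{\le y}$ exceeds $H$ is
$$\ll\frac{X^2}{L^2}\sum_{d>H,\ P(d)\le y}\frac{\log2d}d.$$
We fix first $y>\max(7,|h|)$ and then $H$, both so large that these exceptions make up at most half of the pairs.

Put $r=m/m_{\le y}$ and $r'=m'/m'_{\le y}$. We obtain $\gg(X/L)^2$ distinct pairs $(r,r')$ with $r>1$, with $rr'$ squarefree and with $P^-(rr')>y$. Every $p\mid r'$ satisfies $p\le2Hr'_{<p}$. The same holds for $r$ in cases (i) and (iii), while $r$ is prime in case (ii).

Fix $j$ with $2^j>\max(y,2H)$. By the Chinese remainder theorem, choose $n_0>|h|$ such that, in the respective cases,
\begin{enumerate}
\item[(i)] $2^j\mid n_0$ and $3^j\mid n_0+h$;
\item[(ii)] $2^j\mid n_0+h$ and $n_0\equiv1\pmod p$ for all odd $p\le y$;
\item[(iii)] $2^j\mid n_0$ and $n_0+h\equiv15\cdot7^j\pmod{225\cdot7^j}$.
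\end{enumerate}
Put $m_0=(n_0)_{\le y}$ and $m_0'=(n_0+h)_{\le y}$. In case (i), $m_0'$ is divisible by $2\cdot3^j$. In case (iii), it is odd and its factorization begins $3\cdot5\cdot7^i$ with $i\ge j$. In all three cases, \eqref{grow} shows that $m_0'\in\cA$, and we have $m_0'>2H$. Similarly, $m_0\in\cB$ and $m_0>2H$ in cases (i) and (iii), while $m_0=1$ in case (ii).

Applying \eqref{grow} again, we find that $n=m_0r\in\cB$ and $n'=m_0'r'\in\cA$ for each of our pairs $(r,r')$. Both $n$ and $n'$ are $O(X)$.

For $p\le y$, we have $\fS_{p^i}(n,n')=\fS_{p^i}(n_0,n_0+h)$. This is positive, since $u=u'=1$ solves the defining congruence. It is independent of $i$ once $p^i\nmid h$. For $p>y$, the prime $p$ does not divide $h$ and divides at most one of $n$ and $n'$. Hence, for $i\ge1$,
$$\fS_{p^i}(n,n')=1-\frac{c_p(n)c_p(n')}{(p-1)^2}\ge1-\frac1{(p-1)^2}.$$
Thus $\fS_{k!}(n,n')\gg1$ for all of our pairs, uniformly in $k$ and $X$. The other terms in \eqref{limit} are nonnegative, so $\fS>0$.
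\end{proof}

\end{document}
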